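\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Skel}{Skel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Stabilized Liouville domains are Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of a Liouville domain of dimension at least $4$ with a disk is Liouville homotopic to a flexible Weinstein domain whenever the product has the homotopy type of a half-dimensional complex. This condition is necessary, and it holds for every $4$-dimensional Liouville domain. As a consequence, such products are classified up to Liouville homotopy by their almost symplectic structures. We then give applications to open books and convex hypersurfaces whose pages or positive regions are not assumed to be Weinstein.
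\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Context}
The positive and negative regions of a convex hypersurface are Liouville domains, and so are the pages of a supporting open book. Most of what can be done with them, including the bypass calculus of \cite{HH18,BCHH,BC24}, requires a Weinstein handle decomposition. Such a decomposition need not exist. A Weinstein domain of dimension $2n$ has the homotopy type of an $n$-dimensional complex, whereas McDuff \cite{McD91}, Geiges \cite{Gei94}, Mitsumatsu \cite{Mit95}, and Massot--Niederkr\"uger--Wendl \cite{MNW13} constructed Liouville domains diffeomorphic to $M^{2n-1}\times[0,1]$ with $M$ closed.

It is natural to ask whether the difference between Liouville and Weinstein domains survives \emph{stabilization}, the passage from $W$ to $W\times D^2$. The boundary of $W\times D^2$ is the open book $\mathcal{OB}(W,\mathrm{id})$. When $W$ is Weinstein, its stabilization is subcritical and is determined by formal data \cite{CE12}. Breen and Christian \cite{BC24} studied this flexibility through bypass attachments, and used it to construct convex hypersurfaces with prescribed Weinstein regions.

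When $W$ is only Liouville, Eliashberg--Ogawa--Yoshiyasu \cite{EOY21} proved that the \emph{completion} of $W\times D^2$ is symplectomorphic to a flexible Weinstein manifold, provided that it has the homotopy type of a half-dimensional complex. A symplectomorphism of completions need not respect the Liouville flows at infinity. It therefore gives no Weinstein structure on the \emph{domain}, and it does not identify contact boundaries; compare \cite{Cou14}. The problem for domains is a separate one, as is pointed out in \cite[\S 1.2]{BCHH}. Breen and Christian \cite{BC25} solved it for the torus bundle domains of Mitsumatsu and Huang \cite{Hua20} by explicit modifications of the Liouville dynamics. To our knowledge the general problem has remained open, even for $\dim W=4$. This paper solves it in all dimensions.

\subsection{Main results}
The \emph{homotopy dimension} $\mathrm{hd}(W)$ is the least dimension of a CW complex homotopy equivalent to $W$. We give $D^2$ its radial Liouville form and round the corners of products.

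\subsubsection{Stabilized Liouville domains}

\begin{theorem}\label{thm:main}
Let $W$ be a Liouville domain of dimension $2n\geq 4$. The following are equivalent:
\begin{enumerate}
\item $\mathrm{hd}(W)\leq n+1$;
\item $W\times D^2$ is Liouville homotopic to a Weinstein domain;
\item $W\times D^2$ is Liouville homotopic to a flexible Weinstein domain.
\end{enumerate}
\end{theorem}

No assumption is made on the dynamics of the Liouville vector field. The theorem determines exactly how many stabilizations a given domain needs.

\begin{corollary}\label{cor:number}
Let $W$ be a Liouville domain of dimension $2n\geq4$ and let $k\geq1$. Then $W\times D^{2k}$ is Liouville homotopic to a Weinstein domain if and only if $k\geq \mathrm{hd}(W)-n$. In particular, every $4$-dimensional Liouville domain becomes Weinstein after one stabilization. In general $n-1$ stabilizations suffice, and this bound is sharp for every $n\geq 2$.
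\end{corollary}

\subsubsection{Open books and convex hypersurfaces}
Two domains are \emph{almost symplectomorphic} if some diffeomorphism between them matches the symplectic forms up to homotopy through nondegenerate $2$-forms. The next statement is known for Weinstein pages \cite{CE12}, where it is the $h$-principle behind \cite[Theorem 1.6]{BC24}.

\begin{corollary}\label{cor:classification}
Let $W$ and $W'$ be Liouville domains of dimension $2n\geq4$ and homotopy dimension at most $n+1$. Then $W\times D^2$ and $W'\times D^2$ are Liouville homotopic, after a diffeomorphism, if and only if they are almost symplectomorphic. In that case $\mathcal{OB}(W,\mathrm{id})$ and $\mathcal{OB}(W',\mathrm{id})$ are contactomorphic.
\end{corollary}

For example, if $W=M^3\times[0,1]$ is any of the $4$-dimensional domains mentioned above, then $\mathcal{OB}(W,\mathrm{id})$ is a flexibly fillable contact structure on $M\times S^2$. We can also remove the Weinstein hypothesis from the construction of convex hypersurfaces in \cite[Corollary 1.3]{BC24}.

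\begin{corollary}\label{cor:darboux}
Let $W$ be a contractible Liouville domain of dimension $2n\geq4$. Then $\mathcal{OB}(W,\mathrm{id})$ is the standard contact sphere. Every Darboux ball of dimension $2n+1$ contains a convex hypersurface whose positive and negative regions are both Liouville homotopic to $W$.
\end{corollary}

\subsubsection{The method}
We argue by induction on dimension. Choose a Donaldson divisor $B\subset W$. Then $W$ consists of $B\times D^2$ and a Liouville cobordism, whose dynamics we make no attempt to understand. If we replace $B\times D^2$ by the product of $B$ with an annulus and keep the same cobordism, we obtain a domain $F$ that is Liouville homotopic to a Weinstein domain. This is a version, for domains, of the decompositions of closed symplectic manifolds due to Biran \cite{Bir01} and Giroux \cite{Gir17}.

After stabilization, the cobordism is attached along a contact submanifold of codimension $2$ with nonempty boundary. Such submanifolds satisfy an $h$-principle due to Gromov. We use it to move the cobordism from one base to another, and so to transfer Weinstein structures from $F\times D^2$ to $W\times D^2$. The induction hypothesis, applied to $B$, controls the two bases. The idea of applying a codimension-$2$ $h$-principle to stabilizations comes from \cite{EOY21}, where it is applied to symplectic embeddings. We do not use the theorem of that paper.

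\subsection{Organization}
Section \ref{sec:prelim} fixes conventions and states the $h$-principles that we quote. In Section \ref{sec:transplant} we move Liouville cobordisms between bases and prove the exchange principle, Proposition \ref{prop:exchange}. In Section \ref{sec:blowup} we construct $B$ and $F$. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:prelim}

Here we record notation for Liouville domains (Section \ref{subsec:liouville}) and the two sources of flexibility used in the paper (Sections \ref{subsec:flexible} and \ref{subsec:gromov}).

\subsection{Liouville domains}\label{subsec:liouville}
A \emph{Liouville domain} is a compact manifold $W$ with a $1$-form $\lambda$ such that $\omega=d\lambda$ is symplectic and the Liouville field $Z$, defined by $\iota_Z\omega=\lambda$, points outward along $\partial W$. We allow corners, provided that $Z$ points outward along every face. We write $\widehat W$ for the completion and $\Skel(W)$ for the set of points whose forward trajectories never reach $\partial W$.

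Contact structures are cooriented, contact embeddings preserve coorientations, and $\Sym$ denotes symplectization. Thus $\widehat W\setminus\Skel(W)=\Sym(\partial W)$. We identify $\partial W$ with the space of trajectories in this set, so that rounding corners or sliding $\partial W$ along trajectories does not change it.

We write $W\simeq W'$ if the two are joined, after a diffeomorphism, by a smooth family of Liouville domains. By Gray's theorem such a family induces a contactomorphism of boundaries, so anything attached to the boundary can be carried along. We say that $W$ is of \emph{Weinstein type}, \emph{flexible type}, or \emph{subcritical type} if $W\simeq W'$ for a Weinstein domain $W'$ of that kind. Subcritical domains count as flexible.

On $\C$ we use coordinates $\mu=|w|^2/2$ and $\vartheta=\arg w$, and the form $\mu\,d\vartheta$. We put the same form on the annulus:
\[
D^2=\{\mu\leq 1\}\subset\C,\qquad \A=[-1,1]_\mu\times S^1_\vartheta\subset T^*S^1 .
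\]
The regions $\{\mu>0\}$ of $\C$ and of $T^*S^1$ are thereby identified.

\subsection{Flexible Weinstein cobordisms}\label{subsec:flexible}
A Weinstein cobordism is \emph{flexible} if it is a composition of elementary cobordisms whose critical attaching spheres form loose links in the sense of Murphy \cite{Mur12}.

\begin{theorem}[Cieliebak--Eliashberg {\cite[Chapters 13 and 14]{CE12}}]\label{thm:CE}
The following hold in dimension $2m\geq6$.
\begin{enumerate}
\item Let $E$ be a cobordism built from $\partial_-E$ with handles of index at most $m$. Let $\eta$ be a nondegenerate $2$-form on $E$ that is a symplectization form near $\partial_-E$. Then $\eta$ is homotopic, relative to a neighborhood of $\partial_-E$, to the symplectic form of a flexible Weinstein structure.
\item Given a flexible Weinstein cobordism and a Morse function on it with no critical points of index greater than $m$, having the two ends as its minimal and maximal regular levels, there is a Weinstein homotopy, fixed near the negative end, to a structure with that Morse function.
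\item Almost symplectomorphic flexible Weinstein domains are Weinstein homotopic after a diffeomorphism.
\end{enumerate}
\end{theorem}

Parts (2) and (3) incorporate the two-index theorem of Cerf theory, as in \cite{CE12}. The construction in (1) proceeds one handle at a time, by $C^0$-small isotopies of the attaching spheres, and so has the following relative form. Suppose that the handles avoid a product strip $T'\times[0,1]\subset E$, with $T'\subset \partial_-E$ compact, and that $\eta$ is the symplectization form near this strip. Then the homotopy can be taken constant near the strip, and the attaching spheres and their loose charts can be taken disjoint from it.

\subsection{Contact embeddings of codimension 2}\label{subsec:gromov}
An \emph{almost contact structure} is a cooriented hyperplane field with a conformal symplectic structure.

\begin{theorem}[Gromov]\label{thm:gromov}
Let $(M,\xi)$ and $(M',\xi')$ be contact manifolds of the same dimension. Let $Y\subset M$ be a compact contact submanifold of codimension $2$, each component of which has nonempty boundary. Let $f_t$, $t\in[0,1]$, be an isotopy of embeddings of a neighborhood of $Y$ into $M'$, with $f_0$ and $f_1$ contact. Suppose that the loop $f_t^*\xi'$ is contractible among almost contact structures. Then $f_0$ and $f_1$ are isotopic through contact embeddings on some smaller neighborhood of $Y$.
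\end{theorem}

This is the one-parameter case of the $h$-principle for isocontact embeddings of open manifolds in codimension $2$; see \cite[\S 3.4.3]{Gro86} and \cite[\S 12.3]{EM02}. To pass to the form above, note that a contraction of the loop makes $f_t|_Y$ a path of formal isocontact embeddings. It also identifies their conformal symplectic normal bundles with that of $Y$. The $h$-principle deforms this path, relative to its endpoints, to a path of isocontact embeddings. The contact neighborhood theorem then extends the new path to a neighborhood of $Y$, using the identifications of normal bundles.

\begin{remark}
Since the parameter is essential for us, we recall the three steps behind this $h$-principle, all of which are parametric. First, the directed embedding theorem for open manifolds deforms $f_t|_Y$ to a path of embeddings with contact images. Second, the $h$-principle for contact structures on open manifolds contracts the resulting loop of contact structures on $Y$. Third, this contraction is realized by moving the embeddings. For the last step, one writes the change of contact form as a sum of small locally supported terms $a^2\,db$. In a neighborhood with contact form $\alpha_Y+\mu\,d\vartheta$, such a term is added by passing to the graph of $w=a\sqrt{2/K}\,e^{iKb}$ for large $K$. The first two steps are where $Y$ must have boundary. For closed $Y$ the statement is false, as transverse knots show.
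\end{remark}

\section{Transplanting Liouville cobordisms}\label{sec:transplant}

In Section \ref{subsec:transplants} we describe how to detach a Liouville cobordism from one domain and attach it to another, as one does with a handle. In Section \ref{subsec:exchange} we give conditions under which this preserves flexible type.

\subsection{Transplants}\label{subsec:transplants}
Let $G$ be a Liouville domain, and let $A\subset\Int G$ be a \emph{Liouville subdomain}, meaning that the Liouville field of $G$ points out of $A$. The flow identifies $\widehat A$ with an open invariant subset of $\widehat G$. We call the compact set
\[
S=\partial A\cap\Skel(G)
\]
the \emph{attaching set}.

\begin{definition}
Let $N\subset\partial A$ be an open neighborhood of $S$. Let $\psi\colon N\to\partial A'$ be a contact embedding into the boundary of another Liouville domain of the same dimension. The \textbf{transplant} $G[\psi]$ is the Liouville domain whose completion is obtained from $\widehat G$ by deleting $\widehat A\setminus\Sym(N)$ and gluing in $\widehat{A'}$ along $\Sym(\psi)$.
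\end{definition}

The domain can be described directly. Every trajectory through $\partial A\setminus S$ reaches $\partial G$. After sliding $\partial G$ along trajectories, we may assume that the transit time is a constant $\ve$ outside a compact subset of $N$. Slide $\partial A'$ so that $\psi$ preserves the contact forms near that compact set, and shrink $N$ accordingly. Now attach a collar of length $\ve$ to $A'$, and replace the part of the collar over $\psi(N)$ by the corresponding part of $G\setminus A$.

The next lemma is immediate from these descriptions.

\begin{lemma}\label{lem:transplant}
Transplants have the following properties.
\begin{enumerate}
\item $G[\psi]$ depends only on the germ of $\psi$ along $S$. It contains $A'$ with attaching set $\psi(S)$, and $G[\psi][\psi']\simeq G[\psi'\circ\psi]$.
\item A smooth family of domains $A'_t$ and contact embeddings $\psi_t\colon N\to\partial A'_t$ gives a Liouville homotopy $G[\psi_t]$.
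\item Suppose that $A'$ is obtained from $A\sqcup A_0$ by attaching Weinstein handles away from $N$, where $A_0$ is a possibly empty Liouville domain. Let $\psi\colon N\to\partial A'$ be the resulting inclusion. Then $G[\psi]$ is obtained from $G\sqcup A_0$ by attaching the same handles. Loose charts disjoint from $N$ remain loose charts.
\end{enumerate}
\end{lemma}

\subsection{The exchange principle}\label{subsec:exchange}

\begin{proposition}\label{prop:exchange}
Let $A\subset G$ be a Liouville subdomain in dimension $2n+2\geq6$, with attaching set $S$. Suppose that $S\subset\Int Y$ and $Y\subset\Int T\subset\partial A$, where:
\begin{enumerate}
\item $Y$ is a compact contact submanifold of codimension $2$ in $\partial A$, each component of which has nonempty boundary;
\item $T$ is a compact submanifold of codimension $0$ in $\partial A$, built from handles of index at most $n$;
\item $(A,T)$ is diffeomorphic to $(T\times[0,1],T\times\{1\})$, up to rounding corners.
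\end{enumerate}
Let $\psi\colon T\to\partial A'$ be a contact embedding. If $A$, $A'$, and $G$ are of flexible type, then so is $G[\psi]$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:transplant}(2) and Gray's theorem, we may assume that $A$ and $A'$ are flexible Weinstein domains. Write $(M,\xi)=\partial A'$, and fix a compact neighborhood $T'\subset\Int T$ of $Y$. We will construct a second contact embedding $\psi'\colon T'\to M$ whose transplant is of flexible type, and then compare it with $\psi$.

\medskip
\noindent\textit{Step 1: Placing $A$ in a collar of $A'$.}
The map $\Sym(\psi)$ embeds a thin collar of $T$ in $A$ into $\Sym(M)$, preserving Liouville forms. After shrinking $A'$ by its flow, we may assume that the image lies in the interior of a piece $C=M\times[0,1]$ of the symplectization, attached to $A'$ along $M\times\{0\}$. By (3), there is an isotopy of embeddings $c_t\colon A\to A$, starting at the identity and fixed near $T'$, that compresses $A$ into this thin collar. Set
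\[
\iota=\Sym(\psi)\circ c_1\colon A\to C .
\]
Let $R\subset C$ be the strip swept out by the forward trajectories of $\iota(T')$.

The forms $c_t^*\omega_A$ join $\omega_A$ to $\iota^*\omega_C$ and are constant near $T'$. Hence $\omega_C$ is homotopic, relative to a neighborhood of $R\cup(M\times\{0\})$, to a nondegenerate $2$-form that equals $\iota_*\omega_A$ near $\iota(A)$.

Consider the cobordism $E=C\setminus\Int\iota(A)$ from $M\sqcup\partial A$ to $M$. It is obtained from a collar of its negative boundary by attaching a copy of $T\times[0,1]$ that joins $M\times\{0\}$ to the face of $A$ opposite to $T$. By (2), it is therefore built from handles of index at most $n+1$ that avoid $R$. The relative form of Theorem \ref{thm:CE}(1) makes $E$ a flexible Weinstein cobordism in which $R$ remains a piece of the symplectization. Set
\[
A''=(A'\sqcup A)\cup E .
\]
As a smooth manifold $A''$ is $A'\cup C$. Its boundary is $M$, with a contact structure $\xi''$ that agrees with $\xi$ on $\psi(T')$. The inclusion of $T'$ into $\partial A''$ along $R$ is the map $\psi$, which we denote by $\psi''$ when its target is $(M,\xi'')$. By Lemma \ref{lem:transplant}(3), $G[\psi'']$ is obtained by attaching a flexible Weinstein cobordism to $G\sqcup A'$. It is thus of flexible type.

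\medskip
\noindent\textit{Step 2: Removing the collar.}
The new structure on $C=\iota(A)\cup E$ is flexible. By Theorem \ref{thm:CE}(2), it is Weinstein homotopic, relative to $M\times\{0\}$, to a structure whose Liouville field is transverse to every slice $M\times\{\tau\}$. Perform this homotopy and then shrink $C$ through the slices. The result is a Liouville homotopy from $A''$ to $A'$.

Read backwards, its boundary contact structures form a path $\xi_t$ on $M$ from $\xi_0=\xi$ to $\xi_1=\xi''$. Gray's theorem gives an isotopy $g_t$ of $M$ with $g_0=\mathrm{id}$ and $g_t^*\xi=\xi_t$. Put $\psi'=g_1\circ\psi|_{T'}$. This is a contact embedding into $(M,\xi)$, and Lemma \ref{lem:transplant}(2) gives $G[\psi']\simeq G[\psi'']$.

\medskip
\noindent\textit{Step 3: Comparing $\psi$ and $\psi'$.}
We claim that the loop $\xi_t|_{\psi(T')}$ is contractible among almost contact structures. Together, Steps 1 and 2 give a path $\eta_\sigma$, $\sigma\in[0,1]$, of nondegenerate $2$-forms on $M\times[0,1]$. It starts at $\omega_C$ and ends at the form obtained in Step 2. Each $\eta_\sigma$ induces an almost contact structure $\zeta_{\sigma,\tau}$ on the slice $M\times\{\tau\}$. Along the sides $\{\sigma=0\}$ and $\{\tau=0\}$ of the parameter square, this structure is $\xi$. The path $\xi_t$ runs along the side $\{\sigma=1\}$, and then back along the part of $\{\tau=1\}$ that comes from Step 2. Along the rest of $\{\tau=1\}$, which comes from Step 1, the structure is constant on $\psi(T')$. The square therefore gives the required contraction.

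Theorem \ref{thm:gromov}, applied to $f_t=g_t\circ\psi$, now shows that $\psi$ and $\psi'$ are contact isotopic near $Y$. Since $S\subset Y$, Lemma \ref{lem:transplant} gives $G[\psi]\simeq G[\psi']\simeq G[\psi'']$.
\end{proof}

\section{Blowing up divisors}\label{sec:blowup}

Let $(W,\lambda)$ be a Liouville domain of dimension $2n\geq4$. We call a properly embedded submanifold $B\subset W$ of codimension $2$ a \emph{standard divisor} if it has a neighborhood
\[
B\times\{\mu\leq\ve\}\subset W,\qquad \lambda=\lambda_B+\mu\,d\vartheta,
\]
that meets $\partial W$ in $\partial B\times\{\mu\leq\ve\}$. Then $(B,\lambda_B)$ is a Liouville domain. The \emph{real blow-up} of $W$ along $B$ is the Liouville domain
\[
F=(W\setminus B)\cup\big(B\times[-1,0]\times S^1\big)
\]
in which the disk $\{\mu\le\ve\}$ is replaced by the annulus $\{-1\leq\mu\leq\ve\}\subset\A$. The goal of this section is the following.

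\begin{proposition}\label{prop:divisor}
After a Liouville homotopy, $W$ contains a standard divisor $B$ such that the real blow-up $F$ is of Weinstein type and the pair $(W,B)$ is $(n-1)$-connected.
\end{proposition}

In Section \ref{subsec:complements} we identify $F$ with a divisor complement, and in Section \ref{subsec:donaldson} we choose the divisor. Throughout, $\lambda=\rho\alpha$ near $\partial W=\{\rho=1\}$, where $\alpha$ is a contact form with kernel $\xi$ and Reeb field $R$.

\subsection{Divisor complements}\label{subsec:complements}
Call $s=x+iy\colon W\to\C$ a \emph{defining function} if
\begin{align}
dx\wedge dy\wedge\omega^{n-1}&>0 &&\text{along } B:=s^{-1}(0),\label{eq:def1}\\
dx\wedge dy\wedge\alpha\wedge(d\alpha)^{n-2}&>0 &&\text{on $\partial W$, along } B\cap\partial W.\label{eq:def2}
\end{align}
These inequalities say that $B$ is a positively cooriented symplectic submanifold, transverse to $\partial W$, and that $(B,\lambda|_B)$ is a Liouville domain. On $W\setminus B$ put
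\[
\phi=-\log|s|,\qquad \theta=\arg s .
\]
Fix $a>0$. We say that $\delta>0$ is \emph{small} if:
\begin{itemize}
\item[(S1)] the Liouville field $Z_a$ of $\lambda-a\,d\theta$ satisfies $Z_a(\phi)>0$ on $\{0<|s|\leq\delta\}$;
\item[(S2)] the inequality in \eqref{eq:def2} holds on $\partial W\cap\{|s|\leq\delta\}$.
\end{itemize}
All $\delta$ close enough to $0$ are small. Indeed, $Z_a(\phi)=Z(\phi)+a\{x,y\}/|s|^2$, where $Z(\phi)=O(1/|s|)$ and the Poisson bracket is positive along $B$ by \eqref{eq:def1}.

For small $\delta$, we consider on $W_\delta=\{|s|\geq\delta\}$ the forms
\[
\beta=(1+u(\rho))\lambda-a\,d\theta,
\]
where $u\geq0$ is supported in a thin collar of $\partial W$ and satisfies
\begin{equation}\label{eq:steep}
u'\geq Ku(1+u),\qquad\qquad 1+u(1)>a\,R(\theta)\ \text{ on }\partial W\cap W_\delta .
\end{equation}

\begin{lemma}\label{lem:complement}
If the collar is thin enough and $K$ is large enough, then $(W_\delta,\beta)$ is a Liouville domain. Its Liouville homotopy class $F(s,a)$ is independent of $\delta$ and $u$. It is unchanged by deformations of $a>0$, of the Liouville domain $W$, and of the defining function $s$.
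\end{lemma}

\begin{proof}
The form $d\beta$ is symplectic because $r=\rho(1+u)$ is increasing. In the collar, let $V$ be the vector field tangent to $\xi$ with $(\iota_Vd\alpha)|_\xi=-d\theta|_\xi$. The Liouville field $Z_\beta$ of $\beta=r\alpha-a\,d\theta$ satisfies
\[
r'Z_\beta=(r-aR(\theta))\,\partial_\rho+a\,(\partial_\rho\theta)\,R+\frac{ar'}{r}V
=Z_a+\rho u\,\partial_\rho+\frac{au'}{1+u}V .
\]
It points outward along $\partial W$ by the second inequality in \eqref{eq:steep}. By (S2), in a thin collar we have $V(\phi)\geq c/|s|^2$ on $\{0<|s|\leq\delta\}$ for some $c>0$. On the same set $\partial_\rho\phi=O(1/|s|)$. For large $K$ it follows that
\[
r'Z_\beta(\phi)\geq Z_a(\phi)+u\big(aKV(\phi)-\rho|\partial_\rho\phi|\big)>0
\]
there. Thus $Z_\beta$ also points outward along $\{|s|=\delta\}$.

In terms of $v=u/(1+u)$, the conditions \eqref{eq:steep} are $v'\geq Kv$ and a lower bound on $v(1)<1$. They define a nonempty convex set, however thin the collar and however large $K$. This gives independence of $u$. In a compact family of the remaining data, including $\delta$, the collar, $K$, and $u$ can be chosen uniformly. This gives the other assertions.
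\end{proof}

\begin{lemma}\label{lem:standard}
Let $s$ be a defining function with zero set $B$. After a Liouville homotopy of $W$, the divisor $B$ is standard and the real blow-up $F$ satisfies $F\simeq F(s,a)$ for every $a>0$.
\end{lemma}

\begin{proof}
Shrink $W$ slightly, so that all data extend past $\partial W$. Choose a symplectic tubular neighborhood $B\times\{\mu\leq\ve\}$ whose framing is homotopic to the one given by $ds$. On it we have $\lambda=\lambda_B+\mu\,d\vartheta+dh$ with $h|_B=0$. Let $\kappa(|w|)$ be a cutoff function, equal to $1$ near $0$, with small support and with $|w|\,|d\kappa|$ uniformly small. Then $d(\kappa h)$ is uniformly close to $\kappa\,dh$. So the Liouville fields of $\lambda-t\,d(\kappa h)$, $t\in[0,1]$, are close to convex combinations of $Z$ and the Liouville field of $\lambda_B+\mu\,d\vartheta$. Both of these point outward along $\partial W$ near $\partial B$, so we have a Liouville homotopy. At its end, $\lambda=\lambda_B+\mu\,d\vartheta$ near $B$.

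Next, slide $\partial W$ along trajectories, fixing $\partial B$, until it agrees with $\partial B\times\C$ near $\partial B$. Now $B$ is standard. Finally, deform $s$ through functions vanishing transversely along $B$ until $s=w$ near $B$. We have defining functions throughout, so $F(s,a)$ has not changed.

The function $R(\theta)$ now vanishes near $\partial B$, so it is bounded on $\partial W\setminus\partial B$. For $a$ close to $0$ we may therefore take $u=0$, together with any $\delta$ such that $\delta^2/2<a$. Near $B$ we then have $\beta=\lambda_B+(\mu-a)\,d\vartheta$. Moving the inner face from $\{\mu=\delta^2/2\}$ to $\{\mu=-1\}$ gives a Liouville homotopy to $(F,\lambda-a\,d\theta)$. Letting $a$ decrease to $0$ gives a Liouville homotopy to $(F,\lambda)$.
\end{proof}

\subsection{Donaldson divisors}\label{subsec:donaldson}
Choose an $\omega$-compatible almost complex structure $J$ such that $J\xi=\xi$ and $J(\rho\,\partial_\rho)=R$ near $\partial W$. With the convention $d^cf=-df\circ J$, we have $\lambda=d^c\rho$ there. Let $g$ be the associated metric. For $k>0$, give the trivial line bundle the connection $\nabla=d-ik\lambda$, and split $\nabla=\partial+\bar\partial$. Below, $c$ and $C$ denote positive constants that are independent of $k$.

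The next lemma is the transversality theorem of Donaldson \cite{Don96} and Auroux \cite{Aur97}, combined with its contact version \cite{IMP00,Moh19}. We need both at once on a manifold with boundary, so we include a proof.

\begin{lemma}\label{lem:donaldson}
There are $C,\eta>0$ such that, for all large $k$, there is a function $s\colon W\to\C$ with
\begin{equation}\label{eq:ah}
|s|\leq C,\quad|\nabla s|\leq Ck^{1/2},\quad|\nabla\nabla s|\leq Ck,\quad|\bar\partial s|\leq C,\quad|\nabla\bar\partial s|\leq Ck^{1/2},
\end{equation}
such that $|\partial s|\geq\eta k^{1/2}$ on $\{|s|\leq\eta\}$ and $\big|\partial s|_\xi\big|\geq\eta k^{1/2}$ on $\partial W\cap\{|s|\leq\eta\}$.
\end{lemma}

\begin{proof}
Measure distances in the metric $kg$, and write $j(s)=(s,k^{-1/2}\partial s)$. Along $\partial W$, write $j_\xi(s)=(s,k^{-1/2}\partial s|_\xi)$. These take values in complex bundles of ranks $n+1$ and $n$. For each $p\in W$ there are peak sections $\sigma_{p,0},\dots,\sigma_{p,n}$, namely a Gaussian and its products with rescaled complex coordinates \cite{Don96,Aur97}. They satisfy \eqref{eq:ah} with an extra factor $e^{-c\,\mathrm{dist}(p,\cdot)^2}$. On the unit ball $U_p$ about $p$, their jets $j(\sigma_{p,i})$ form a uniformly nondegenerate basis.

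Fix a maximal $1$-separated set $P\subset W$, and let $s=\sum_{p\in P}\sum_i a_{p,i}\sigma_{p,i}$, where the coefficients are independent and uniformly distributed in the unit disk. Then \eqref{eq:ah} always holds. For small $\ve>0$, put $L=\ve^{-1/(4n)}$, and let $s_p$ be the part of the sum indexed by points within distance $L$ of $p$. On $U_p$ we have $|j(s)-j(s_p)|\leq Ce^{-cL^2}\leq\ve/2$. Let $\mathcal{E}_p$ be the event that $|j(s_p)|\leq\ve$ somewhere on $U_p\cap W$, or that $|j_\xi(s_p)|\leq\ve$ somewhere on $U_p\cap\partial W$.

At each point of $U_p$ the random jet has bounded density, as one sees by conditioning on all coefficients other than the $a_{p,i}$. Its norm is $C$-Lipschitz as a function of the point. Cover $U_p\cap W$ and $U_p\cap\partial W$ by balls of radius $\ve$. This gives
\[
\mathbb{P}(\mathcal{E}_p)\leq C\ve^{-2n}\ve^{2n+2}+C\ve^{-(2n-1)}\ve^{2n}\leq C\ve .
\]
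Each $\mathcal{E}_p$ is jointly independent of all but at most $CL^{2n}=C\ve^{-1/2}$ of the other events. For $\ve$ small enough, independently of $k$, the Lov\'asz local lemma \cite{EL75} provides coefficients for which no $\mathcal{E}_p$ occurs. Then $|j(s)|\geq\ve/2$ on $W$ and $|j_\xi(s)|\geq\ve/2$ on $\partial W$. Take $\eta=\ve/4$.
\end{proof}

Fix such an $s$, with $k$ large. We have $ds=\nabla s$ along $B=s^{-1}(0)$, and $ds|_\xi=\nabla s|_\xi$ along $\partial W$. Since $\partial s$ dominates $\bar\partial s$ on $\{|s|\le\eta\}$, both on $TW$ and on $\xi$, it follows that $s$ is a defining function and that (S2) holds with $\delta=\eta$. From $\nabla s/s=d\log|s|+i(d\theta-k\lambda)$ we obtain
\begin{equation}\label{eq:gamma}
k\lambda-d\theta=d^c\phi+\gamma,\qquad \gamma=-2\,\mathrm{Im}(\bar\partial s/s).
\end{equation}
On $\{0<|s|\leq\eta\}$ we have $|\gamma|\leq C/|s|$ and $|d\phi|\geq ck^{1/2}/|s|$. The $\omega$-dual of $d^c\phi$ is the gradient of $\phi$, so (S1) holds with $a=1/k$ and $\delta=\eta$. Finally, for any $\eta'>0$ independent of $k$, the estimates \eqref{eq:ah} give
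\begin{equation}\label{eq:error}
|\gamma|\leq C,\qquad|d\gamma|\leq Ck^{1/2},\qquad |d\phi|\leq Ck^{1/2}\qquad\text{on }\{|s|\geq\eta'\},
\end{equation}
where $C$ may depend on $\eta'$.

\begin{lemma}\label{lem:weinstein}
For large $k$, the complement $F(s,1/k)$ is of Weinstein type.
\end{lemma}

\begin{proof}
Take $\delta=\eta$ and $u$ as in Lemma \ref{lem:complement}. Let $\chi$ be the primitive of $u$ that vanishes outside the collar. On $W_\eta$ put
\[
\Psi=\phi+k\chi(\rho),\qquad \beta_t=d^c\Psi+t\gamma,\quad t\in[0,1].
\]
By \eqref{eq:gamma}, $\beta_1=k\beta$. The form $\Omega=d\beta_1=k(1+u)\omega+ku'\,d\rho\wedge\lambda$ is compatible with $J$. Its metric $h$ satisfies $h\geq k(1+u)g$, with equality on $\xi$ and outside the collar. By \eqref{eq:error},
\[
|d\gamma|_h\leq Ck^{-1/2},\qquad|\gamma|_h\leq Ck^{-1/2}(1+u)^{-1/2}.
\]
In particular, $d\beta_t=\Omega-(1-t)\,d\gamma$ tames $J$ for all $t$.

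We now choose $u$ so that every $\beta_t$ is outward along both faces. The restriction of $\beta_t$ to $\partial W\cap W_\eta$ is $ku(1)\alpha$ plus a compact family of $1$-forms that does not depend on $u$. For $u(1)$ large it is a positive contact form, which means that the Liouville field points outward there. Fix such a value $u(1)$. Then choose $u$, supported in a thin collar, with $u'\geq K'u$ for a very large $K'$. Since $h\geq ku'\,d\rho^2$, we get
\[
|k\,d\chi|_h=ku\,|d\rho|_h\leq\sqrt{k\,u(1)/K'},
\]
which we make smaller than $k^{-1/2}(1+u(1))^{-1/2}$.

On $\{|s|=\eta\}$ we have $|d\phi|_h\geq c(1+u)^{-1/2}$. In the collar this follows from the lower bound on $\partial s|_\xi$. Thus, along this face,
\[
|\beta_t-d^c\phi|_h\leq Ck^{-1/2}|d\phi|_h,\qquad |d\beta_t-\Omega|_h\leq Ck^{-1/2}.
\]
So the Liouville field of $\beta_t$ is relatively close to the $h$-gradient of $\phi$, and it points outward. Hence $\beta_t$ is a Liouville homotopy.

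A $C^\infty$-small perturbation makes $\Psi$ Morse. The Liouville field $Z_0$ of $\beta_0=d^c\Psi$ satisfies $d\Psi(Z_0)=d\beta_0(Z_0,JZ_0)$. Since $d\beta_0$ tames $J$, the field $Z_0$ is gradient-like for $\Psi$. After rounding corners, we modify $\Psi$ in a collar of the boundary so that it is constant on the boundary and still increases along $Z_0$. This is a Weinstein structure.
\end{proof}

\begin{lemma}\label{lem:lefschetz}
For large $k$, the pair $(W,B)$ is $(n-1)$-connected.
\end{lemma}

\begin{proof}
Extend $\rho$ smoothly over $W$, and consider $f=\log|s|+bk^{1/2}\rho$ on $W\setminus B$, where $b$ is a constant. All critical points of $f|_{\partial W}$ lie in $\{|s|>\eta\}$. By \eqref{eq:error}, we can choose $b$, independently of $k$, so that $f$ increases in the outward direction at each of them. Next choose $\eta'\leq\eta$, independently of $k$, so that $d\phi$ dominates $bk^{1/2}d\rho$ on $\{0<|s|\leq\eta'\}$. Then $f$ has no critical points in that set.

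On $\{|s|\geq\eta'\}$ the form $dd^c(-f)=k\omega+O(k^{1/2})$ tames $J$. So after a small perturbation, every interior critical point of $f$ is nondegenerate of index at least $n$. Boundary critical points at which $f$ increases outward do not change the homotopy type of sublevel sets. The very negative sublevel sets, together with $B$, are tubular neighborhoods of $B$. Therefore $W$ is obtained from $B$, up to homotopy, by attaching cells of dimension at least $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:divisor}]
Take $s$ from Lemma \ref{lem:donaldson} with $k$ large, and apply Lemmas \ref{lem:standard}, \ref{lem:weinstein}, and \ref{lem:lefschetz}.
\end{proof}

\section{Stabilized Liouville domains}\label{sec:proof}

We prove Theorem \ref{thm:main} in Section \ref{subsec:mainproof} and deduce its corollaries in Section \ref{subsec:applications}. It is convenient to use a cohomological form of the hypothesis. We write $\mathrm{cd}(W)\leq d$ if $H^j(W;\mathcal{M})=0$ for all $j>d$ and all local systems $\mathcal{M}$. Clearly $\mathrm{hd}(W)\leq d$ implies $\mathrm{cd}(W)\leq d$.

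\subsection{Proof of the main theorem}\label{subsec:mainproof}
We first remove the critical handles from a flexible domain whose cohomology allows it. The algebraic device is standard in surgery theory.

\begin{lemma}\label{lem:subcritical}
Let $\Sigma$ be a connected Liouville domain of flexible type and of dimension $2n\geq6$, with $\mathrm{cd}(\Sigma)\leq n-1$. Then there are Liouville domains $\Sigma\subset\Sigma_1\subset\Sigma_2$ such that:
\begin{enumerate}
\item $\Sigma_1$ is obtained from $\Sigma$ by attaching Weinstein $(n-1)$-handles, and is of subcritical type;
\item the cobordism $\Sigma_2\setminus\Int\Sigma$ is Liouville homotopic, relative to its negative end, to a trivial cobordism.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth handle decomposition of $\Sigma$ with handles of index at most $n$, attached in order of index. Let $C_*$ be the handle chain complex over $\mathbb{Z}[\pi_1\Sigma]$. Since $H^n(\Sigma;C_n)=0$, the identity of $C_n$ is a coboundary. That is, there is a homomorphism $r\colon C_{n-1}\to C_n$ with $r\circ\partial=\mathrm{id}$.

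Attach to $\Sigma$ one canceling pair of Weinstein handles of indices $n-1$ and $n$ for each $n$-handle of the decomposition. Call the result $\Sigma_2$, and let $\Sigma_1$ be the union of $\Sigma$ and the new $(n-1)$-handles. Then (2) holds, and $\Sigma_1$ is of flexible type.

The $(n-1)$-chains of $\Sigma_1$ are $C_{n-1}\oplus C_n$. Slide the old $(n-1)$-handles over the new ones so as to realize the change of basis $(x,y)\mapsto(x,y+r(x))$. The new handles are still attached along null-homotopic spheres, and the incidence matrix between the $n$-handles and the new handles is now the identity. These handles therefore form an $s$-cobordism of dimension $2n\geq6$, which is a product. So $\Sigma_1$ has a Morse function with all indices at most $n-1$. By Theorem \ref{thm:CE}(2), it is of subcritical type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear. We prove the following statement by induction on $n\geq2$:
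\begin{quote}
\emph{If $W^{2n}$ is a connected Liouville domain with $\mathrm{cd}(W)\leq n+1$, then $W\times D^2$ is of flexible type.}
\end{quote}
Let $B\subset W$ and $F$ be as in Proposition \ref{prop:divisor}. Note that $B$ is connected.

\medskip
\noindent\textit{Step 1: The stabilization of $W$ is a transplant.}
The Liouville flow extends the standard neighborhood of $B$ to open invariant subsets
\[
\widehat B\times\C\subset\widehat W,\qquad \widehat B\times T^*S^1\subset\widehat F .
\]
Deleting the closed subsets $\widehat B\times\{0\}$ and $\widehat B\times\{\mu\leq0\}$ leaves the same Liouville manifold in both cases. So $W$ is the transplant of $F$ from $B\times\A$ to $B\times D^2$. Here and below we enlarge ambient domains inside their completions as needed. The attaching set is a compact subset of $\widehat B\times\{\mu=1\}$. After enlarging $B$ inside $\widehat B$, we may assume that it lies in $\Int B\times\{\mu=1\}$.

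Now multiply everything by a second copy of $\C$. Let $\Sigma\subset\widehat B\times\C$ be a Liouville domain that contains $B\times\{0\}$ in its interior, so that $\Sigma\simeq B\times D^2$. Then $W\times D^2$ is the transplant of $F\times D^2$ from $\Sigma\times\A$ to $\Sigma\times D^2$, along the identity of $\Sigma\times\{\mu=1\}$. The skeleton of a stabilization lies over the center of the stabilizing disk. Hence the attaching set lies in the interior of
\[
Y=(B\times\{0\})\times\{\mu=1\}\ \subset\ \Sigma\times\{\mu=1\}.
\]
This is a connected contact submanifold of codimension $2$, with nonempty boundary $\partial B\times S^1$.

\medskip
\noindent\textit{Step 2: Applying the induction hypothesis.}
If $n=2$, then $B$ is a surface, which is of Weinstein type. So $\Sigma$ is of subcritical type, and we put $\Sigma_1=\Sigma_2=\Sigma$.

Suppose that $n\geq3$. Let $F_0$ be the complement in $W$ of an open tubular neighborhood of $B$. It is homotopy equivalent to $F$, so $\mathrm{cd}(F_0)\leq n$. For a local system $\mathcal{M}$ on $W$, the Thom isomorphism gives an exact sequence
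\[
H^{j+1}(F_0;\mathcal{M})\longrightarrow H^j(B;\mathcal{M})\longrightarrow H^{j+2}(W;\mathcal{M}).
\]
Both outer groups vanish for $j\geq n$. Since $(W,B)$ is $2$-connected, every local system on $B$ extends to $W$. Thus $\mathrm{cd}(B)\leq n-1$. By the induction hypothesis, $\Sigma\simeq B\times D^2$ is of flexible type. Let $\Sigma\subset\Sigma_1\subset\Sigma_2$ be the domains given by Lemma \ref{lem:subcritical}.

\medskip
\noindent\textit{Step 3: The exchange.}
Set
\[
A=\Sigma_1\times\A,\qquad A'=\Sigma_2\times D^2,\qquad T=\Sigma_1\times\{\mu=1\}\subset\partial A,
\]
and let $\psi\colon T\to\partial A'$ be the inclusion. Let $G$ be the transplant of $F\times D^2$ from $\Sigma\times\A$ to $A$. Shrinking $\Sigma_2$ to $\Sigma$ as in Lemma \ref{lem:subcritical}(2) does not affect a neighborhood of $Y$. By Lemma \ref{lem:transplant} and Step 1, it follows that
\[
G[\psi]\simeq W\times D^2 .
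\]

It remains to check the hypotheses of Proposition \ref{prop:exchange}. We have seen that $Y$ satisfies (1). The domain $\Sigma_1$ is built from handles of index at most $n-1$, so $T=\Sigma_1\times S^1$ satisfies (2). Condition (3) holds because $A=T\times[-1,1]$. The domain $A$ is of subcritical type because $\Sigma_1$ is. The domain $A'$ is of subcritical type because it is the stabilization of a domain of Weinstein type.

Finally we consider $G$. Deform the form on $\A$ near $\{\mu=0\}$ to a Weinstein form with two zeros and the same skeleton. By Lemma \ref{lem:transplant}(2), this changes the transplants only by Liouville homotopies. Now $A$ is obtained from $\Sigma\times\A$ by attaching Weinstein handles of indices $n-1$ and $n$. Their stable manifolds lie in $\{\mu=0\}$, so they are attached away from a neighborhood of $Y$. By Lemma \ref{lem:transplant}(3), $G$ is obtained from $F\times D^2$ by attaching these handles, which are subcritical in dimension $2n+2$. Since $F$ is of Weinstein type, $G$ is of subcritical type.

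Proposition \ref{prop:exchange} now shows that $W\times D^2$ is of flexible type.
\end{proof}

\subsection{Applications}\label{subsec:applications}

\begin{proof}[Proof of Corollary \ref{cor:number}]
Apply Theorem \ref{thm:main} to $W\times D^{2k-2}$, which has dimension $2(n+k-1)$ and the same homotopy dimension as $W$. Since $W$ has no closed components, $\mathrm{hd}(W)\leq2n-1$. Equality holds for the domains $M^{2n-1}\times[0,1]$, which exist for all $n\geq2$ by \cite{MNW13}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
A Liouville homotopy gives an almost symplectomorphism. Conversely, both stabilizations are of flexible type by Theorem \ref{thm:main}, so Theorem \ref{thm:CE}(3) applies. The last assertion follows from Gray's theorem, because $\partial(W\times D^2)=\mathcal{OB}(W,\mathrm{id})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:darboux}]
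The manifold $W\times D^2$ is contractible and has dimension at least $6$. Its boundary $(W\times S^1)\cup(\partial W\times D^2)$ is simply connected by van Kampen's theorem. It is therefore diffeomorphic to a ball, by the $h$-cobordism theorem. A ball has a unique almost symplectic structure inducing a given orientation. By Corollary \ref{cor:classification} with $W'=D^{2n}$, the open book $\mathcal{OB}(W,\mathrm{id})$ is the standard sphere.

A page has a neighborhood $(W\times[-\ve,\ve],\,dt+\lambda)$. Its rounded boundary is convex, and both regions are Liouville homotopic to $W$. This neighborhood misses a point of the sphere, so it embeds in standard $\mathbb{R}^{2n+1}$. After a contact dilation it embeds in any Darboux ball.
\end{proof}

\begin{remark}
The hypothesis on homotopy dimension enters the proof only in Step 2. When $\mathrm{hd}(W)>n+1$, we do not know whether $W\times D^2$ is still determined up to Liouville homotopy by its almost symplectic structure.
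\end{remark}

\end{document}
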